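\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}
\newcommand{\GL}{\mathrm{GL}_2(\Z)}

\title{Coincidences among Dehn surgeries on links are computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two links in closed oriented 3--manifolds, we show that the pairs of Dehn surgeries on them which yield the same oriented manifold form a finite union of polynomial families, and that these families can be computed. We deduce an algorithm which decides whether a link is determined by its complement, and which describes and counts all the links having that complement. Finally, we show that the links in $S^3$ with a given complement can be made to correspond to the solutions of an arbitrary Boolean formula, so that the decision problem is coNP--hard.
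\end{abstract}

Our 3--manifolds are compact and oriented, with boundary a possibly empty union of tori, and homeomorphisms between them preserve orientation. They are given to algorithms by triangulations. Two links in a closed connected manifold $Y$ are equivalent if a homeomorphism of $Y$ carries one to the other, without regard to the order or orientation of their components. Links have homeomorphic complements exactly when they have homeomorphic exteriors \cite{Edw64}, and a link is determined by its complement if every link in $Y$ with the same exterior is equivalent to it. Gordon and Luecke \cite{GL89} proved that knots in $S^3$ have this property. Links often do not. One may twist along a disk or an annulus spanned by some of the components, and Berge \cite{Ber91} found examples of a subtler kind.

We consider three questions. The first two were raised, for $Y=S^3$, by Mangum and Stanford \cite{MS01}, who answered them for homologically trivial Brunnian links.

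1) Which links are determined by their complements?

2) What are all the links that share the complement of a given link?

3) More generally, when does a surgery on one given link produce the same manifold as a surgery on another, or as a second surgery on the same link?

We will answer all three by algorithms, for arbitrary links in arbitrary closed manifolds. The solutions to Question 3 always form finitely many polynomial families, which can be computed (Theorem~\ref{thm:main}, our main result). A special case of this answers Question 2. From the families one can tell whether the number of links with the given complement is finite, and find that number (Theorem~\ref{thm:links} and Algorithm~\ref{alg}), which answers Question 1. No simple criterion should be expected, because the problem is coNP--hard already in $S^3$ (Theorem~\ref{thm:boolean} and Corollary~\ref{cor:hard}).

Gordon \cite{Gor02} showed that, apart from twisting phenomena, only finitely many links in $S^3$ share a complement. Rieck and Yamashita \cite{RY16} studied the fillings of a link exterior by a recursion over partial fillings. Jaco and Sedgwick \cite{JS03} gave an algorithm to recognize knot exteriors in $S^3$, and Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW18} gave one to recognize all submanifolds of $S^3$, by changing the embedding until some meridian is short. Our induction uses these ideas. The closest earlier result is that of Schmalian \cite{Sch25}, who showed how to decide whether one given manifold is a Dehn filling of another, by following the JSJ decomposition under filling and solving Diophantine equations. Here both manifolds vary, and we find all the solutions. For hyperbolic knots, Futer, Purcell and Schleimer \cite{FPS22,FPS24} reduced Question 3 to a finite search. No such reduction exists for links, where infinite families of coincidences occur even for hyperbolic exteriors; see Ren \cite{Ren26}. We do not settle the conjecture that knots in all closed manifolds are determined by their complements, apart from the solid torus exceptions (\cite[Problem 1.81]{Kir97}; see \cite{Lee26} for recent progress). Our algorithm decides each instance of it.

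Let $X$ be a connected manifold with $n$ boundary tori, and fix a basis for the first homology of each. A slope is then a primitive vector in $\Z^2$, with opposite vectors giving the same filling. For an $n$--tuple $s$ of slopes, $X(s)$ denotes the Dehn filling. Given a second manifold $X'$ with $n'$ boundary tori, set
\[
R(X,X')=\{(s,s') : X(s)\cong X'(s')\}\subset \Z^{2n+2n'} .
\]
A \textbf{polynomial family} is the image of a map $\Z^r\to\Z^m$ given by polynomials with integer coefficients. The nonnegative integers are a polynomial family by the four squares theorem, and $\SL$ is one by a theorem of Vaserstein \cite{Vas10}.

We will use geometrization in its algorithmic form \cite{Mat07,Kup19}. Thus one can compute the prime and JSJ decompositions of a manifold, the gluing maps, and the fibrations of the Seifert pieces. For the hyperbolic pieces one can compute the cusp shapes, a positive lower bound for the systole, and the finitely many isometries between any two. We will also use the following effective version of Thurston's Dehn filling theorem (\cite{HK08} and \cite[Corollaries 6.13 and 7.20]{FPS22}).

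\begin{quote}
(H) \ Let $H$ be hyperbolic of finite volume, and let $\epsilon>0$ be less than $1/20$ and less than half the systole of $H$. One can compute $N$ with the following property. If some cusps of $H$ are filled, each along a slope having a coordinate of absolute value greater than $N$, then the result is hyperbolic, and its primitive closed geodesics of length less than $\epsilon$ are exactly the cores of the filling.
\end{quote}

We begin with the algebra that we need. Let $T=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. A \textbf{word} is a formal product of fixed matrices in $\GL$ and powers $T^{\pm k}$, where the exponents $k$ are integer variables. A variable may occur more than once.

\begin{lemma}\label{lem:words}
\begin{enumerate}
\item Consider a finite system of equations between words, together with linear equations in the variables. Its solution set is a finite union of polynomial families, which can be computed.
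\item Given words $U,V$ of determinant $1$, one can compute finitely many words $C_1,\dots,C_m$, involving two further variables, with the following property. Suppose that, for some values of the variables, $U$ has infinite order and is conjugate to $V$ by a matrix of determinant $d$. Then $C_iU=VC_i$ for some $C_i$ of determinant $d$ and some values of the further variables.
\end{enumerate}
\end{lemma}

\begin{proof}
A set is semilinear if it is a finite union of sets $v_0+\mathbb N v_1+\dots+\mathbb N v_r$. Lohrey \cite{Loh20} proved that, in a word hyperbolic group, the solutions in $\mathbb N^m$ of an equation $u_1^{k_1}w_1\cdots u_m^{k_m}w_m=1$ form a computable semilinear set. This applies to the virtually free group $\GL$. Semilinear sets are effectively closed under intersection, projection and the imposition of linear equations \cite{GS66}. Hence we may allow systems and repeated variables, and may write integer variables as differences of nonnegative ones. The four squares theorem now gives the first statement.

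For the second, let $\GL$ act on the trivalent tree dual to the Farey tessellation, and fix a vertex $o$. The action is proper. Spell out $U$ as a product of its fixed matrices and letters $T^{\pm1}$. The prefixes $P$ of this spelling give vertices $Po$, and joining consecutive ones gives a path from $o$ to $Uo$. Every point of the path is within a computable distance of some $Po$, independent of the variables. As $U$ has infinite order, it has an axis, which is covered by the translates of the path under powers of $U$. The same holds for $V$.

Suppose $CU=VC$. Then $C$ takes the axis of $U$ to that of $V$. After replacing $C$ by some $V^jC$, we can therefore find prefixes $P$ of $U$ and $P'$ of $V$ with $CPo$ within a computable distance of $P'o$. So $C=P'DP^{-1}$, with $D$ in a computable finite set. Finally, every prefix is a value of one of finitely many words having one further variable.
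\end{proof}

Next we put closed manifolds into a normal form. A \textbf{block} is a finite volume hyperbolic manifold, a solid torus, a copy of $T^2\times I$, or a \textbf{bundle}. By a bundle we mean a circle bundle over a surface with nonempty boundary, where the surface is a M\"obius band or has negative Euler characteristic. We write $K$ for the bundle over the M\"obius band. It has a second Seifert fibration, over a disk with two cone points of order $2$, and we call the fibers of both fibrations the fibers of $K$. Every other bundle has only one fibration up to isotopy.

Give each boundary torus of a block a positively oriented basis, so that gluing maps have determinant $-1$. For a solid torus, take the second basis vector to be the meridian. For a bundle, take a basis $(\sigma,f)$, where $\sigma$ lies on a fixed section and $f$ is the fiber, coherently oriented if the base is orientable. Filling along $a\sigma+bf$, with $a\neq0$, adds a fiber of multiplicity $|a|$ and contributes $-b/a$ to the Euler number.

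A homeomorphism between two blocks determines a bijection of their boundary tori and a matrix for each torus. For hyperbolic blocks there are finitely many possibilities. For solid tori the possible matrices are $\pm T^p$. For two bundles over the same surface every bijection occurs, and the possible tuples of matrices are
\begin{equation}\label{eq:bundle}
(\pm T^{p_1},\dots,\pm T^{p_m}),\qquad p_1+\dots+p_m=0 .
\end{equation}
Here the signs are all equal if the base is orientable, and are arbitrary otherwise.

Fix $\epsilon<1/20$. The \textbf{standard decomposition} into blocks of a closed prime manifold $Y\not\cong S^3$ is defined as follows.

If $Y$ is a lens space or $S^2\times S^1$, cut it into two solid tori. If it is a torus bundle with Anosov monodromy, cut it along one fiber.

If $Y$ is any other Seifert manifold, then its fibration is unique up to homeomorphism, except that the prism manifolds and one flat manifold have two. One of the two is over a sphere with cone orders $(2,2,a)$, or over a sphere with cone orders $(2,2,2,2)$ and with Euler number $0$. We choose the other, whose base is nonorientable. Cut out neighborhoods of the singular fibers, or of one regular fiber if there are no singular ones.

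In the remaining cases, cut along the JSJ tori. Then cut out neighborhoods of the singular fibers of the Seifert pieces other than $K$, and of the geodesics of length less than $\epsilon$ in the hyperbolic pieces.

The standard decomposition is unique up to homeomorphism of $Y$. This follows from the classification of lens spaces and Seifert manifolds \cite{JN83}, the uniqueness of the JSJ decomposition, and Mostow rigidity.

We now define a group $\Tw(X)$ of twists, acting on tuples of slopes. Suppose first that $X$ is irreducible. If $X$ is a solid torus, the group is generated by the twist along a meridian disk. If $X=T^2\times I$, it is $\SL$, acting on both ends at once. Otherwise it is generated by the twists along vertical annuli joining two components of $\partial X$ in the same Seifert piece. Such a twist acts by $T$ on one of the two tori and by $T^{-1}$ on the other. In general, $\Tw(X)$ is the product of these groups over the prime summands of $X$ with boundary. Its elements are induced by homeomorphisms of $X$, and as a set of matrices it is a polynomial family.

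A \textbf{pattern} for $X$ consists of finitely many blocks, a pairing of their boundary tori, a gluing matrix for each pair, and an $n$--tuple $s$ of slopes. Each gluing matrix is either a word or a \textbf{free matrix}, that is, a variable ranging over the integer matrices of determinant $-1$. No free matrix is used for two gluings. The tuple $s$ is a polynomial function of the integer variables and the free matrices. We require that gluing the blocks produce $X(s)$ for \emph{all} values of the variables.

\begin{theorem}\label{thm:patterns}
Let $X$ be irreducible with nonempty boundary, and let $\epsilon<1/20$ be less than half the systole of each hyperbolic piece of $X$. One can compute a finite set $F$ of slopes on $\partial X$ and finitely many patterns for $X$ so that every tuple $s$ satisfies one of the following.
\begin{enumerate}
\item For some $g\in\Tw(X)$, an entry of $gs$ lies in $F$.
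\item The manifold $X(s)$ is prime and is not $S^3$, and for some values of its variables one of the patterns gives both $s$ and the standard decomposition of $X(s)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first dispose of three special cases. If $X=T^2\times I$, any nonempty $F$ will do. If $X$ is a solid torus, let $F$ contain the meridian and one longitude, with both signs. The pattern is two solid tori glued by a free matrix.

If $X=K$, let $F$ contain both fibers, with both signs. View $K$ as fibered over the disk with two cone points, with fiber $f$. A slope $\pm(\sigma+kf)$ outside $F$ gives a lens space other than $S^3$. It is the union of neighborhoods of the two singular fibers, glued by a word in $k$. Every other slope outside $F$ gives a prism manifold, and the pattern is $K$ glued to a solid torus by a free matrix.

In all other cases, cut $X$ along its JSJ tori, and cut out neighborhoods of the singular fibers of the Seifert pieces other than $K$. We call the resulting blocks the \emph{original} blocks. None is $T^2\times I$, and every original bundle meeting $\partial X$ has a base of negative Euler characteristic. By the minimality of the JSJ decomposition, we have:

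\begin{quote}
$(*)$ \ Along an interior torus, a fiber of an original bundle on one side is never a fiber of a bundle, or the meridian of a solid torus, on the other side.
\end{quote}

Let $F$ be the set of slopes on $\partial X$ whose coordinates have absolute value at most $N$, where $N\geq 2$ is to be chosen. Below, ``large'' and ``near'' refer to the limit $N\to\infty$, and nearness of slopes is measured in $\mathbb{RP}^1$. Each estimate is uniform in $s$, and depends explicitly on the finitely many gluing matrices of $X$ or comes from (H). A sufficient value of $N$ can therefore be computed.

Suppose that $s$ does not satisfy the first alternative. Consider a torus of $\partial X$ lying in a bundle, with slope $a\sigma+bf$. Then $a\neq0$. Call the torus \emph{light} if $|a|\leq2$. A light torus has $|b|>N$. Moreover, it is the only component of $\partial X$ in its bundle, since otherwise we could twist until $|b|\le 2$. Its slope is $\pm(\sigma+kf)$ or $\pm(2\sigma+(2k+1)f)$, with $|k|$ large.

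There are finitely many ways to choose the light tori and one of these forms for each. For every such choice we build a pattern. Attach a solid torus to each light torus by a word in its variable $k$, and to each other torus of $\partial X$ by a free matrix. Then make the following changes.

(a) Suppose a light torus has $|a|=1$ and its bundle has another boundary torus. Absorb the solid torus into the bundle. The base loses a boundary component, and the gluing matrix on another boundary torus is multiplied by $T^{\pm k}$.

(b) If the base has become an annulus, call the block a \emph{neck}. A neck is $T^2\times I$, so we can delete it and compose the gluing maps. If all the blocks are necks, we keep one of them.

(c) Suppose a bundle that had a light torus now lies over a pair of pants, and that two solid tori of multiplicity $2$ are attached to it directly, with no necks between. Replace these three blocks by a copy of $K$. By twisting, any dependence on $k$ is first moved to the third boundary torus, so its gluing matrix is again a word.

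These changes are valid for all values of the variables. They do not affect the free matrices, because a light torus is the only component of $\partial X$ in its bundle. So we have a pattern, and it remains to show that it gives the standard decomposition of $X(s)$. We need two observations.

First, suppose that (a) or (c) creates a copy of $K$ from an original bundle with fiber $f$. One fiber of this copy is $f$. The other is $\sigma+cf$, where $c$ differs from $\pm k$ by a constant, so it is a long vector near $f$.

Second, a neck carries $a\sigma+bf$ on one end to $\pm(a\sigma-(b+ka)f)$ on the other. A real vector which enters a definite distance away from the fiber thus leaves near the fiber, with its length multiplied by a large factor. By $(*)$, it is then a definite distance from the fibers or meridian of the next block, so the observation applies again if that block is a neck. By $(*)$ and the first observation, it applies initially to a fiber of any bundle, or the meridian of any solid torus, adjacent to a neck. Such a slope therefore emerges from a chain of necks as a long vector near the fiber of the last neck.

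Suppose all the blocks are necks, so that $X(s)$ is a torus bundle. On the torus entering the first neck, consider the closed interval of directions outside a small neighborhood of its fiber. The monodromy maps this interval into itself and lengthens every vector in it. It therefore has a real eigenvalue of absolute value greater than $1$, and the decomposition is standard.

Now suppose that not all the blocks are necks. The two observations show that, wherever two bundles meet in the pattern, no fiber of one is a fiber of the other. Consider the block to which a solid torus of the pattern is attached.

If it is another solid torus, then the two were joined through necks. Their meridians have large intersection number, so $X(s)$ is a lens space other than $S^3$, with its standard decomposition.

If it is $K$, then the meridian meets each fiber of $K$ at least twice. When the two blocks were joined through necks, both intersection numbers are large. Otherwise the solid torus is an original block, and $K$ was created by (a) or (c). The meridian is then a fixed slope meeting $f$ at least twice, and it has large intersection number with the other fiber. So $X(s)$ is a prism manifold with its standard decomposition.

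If it is hyperbolic, then the meridian is a long vector, either because it is not in $F$ or because it came through necks. By (H), the filled block is hyperbolic, and the cores are exactly its geodesics of length less than $\epsilon$.

If it is a bundle other than $K$, then the solid torus has multiplicity at least $2$, unless it fills the only boundary torus of that bundle. Multiplicity $2$ occurs only for a directly attached solid torus which is original or fills a light torus. Because of (c), the filled bundle does not fiber over a disk with cone orders $(2,2)$ or a sphere with cone orders $(2,2,a)$. If it fibers over a sphere with cone orders $(2,2,2,2)$, then $X$ is a single Seifert piece whose only boundary torus is light. The Euler number is then large, and in particular nonzero.

In the last two cases, merge the solid tori into their neighbors. If no torus remains, then $X(s)$ is hyperbolic, or is a Seifert manifold with a unique fibration. If some tori remain, then the pieces are irreducible with incompressible boundary, each is hyperbolic or Seifert, none is $T^2\times I$, and no fibers match. These tori are then the JSJ tori of the irreducible manifold $X(s)$. This also covers the case where the pattern has no solid tori. In every case the pattern gives the standard decomposition.
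\end{proof}

A pattern describes $X(s)$ correctly even at values of the variables for which it is not standard. This is what lets us use patterns in the main theorem without keeping track of any inequalities.

\begin{theorem}\label{thm:main}
For any $X$ and $X'$, the set $R(X,X')$ is a finite union of polynomial families. There is an algorithm which computes these families from $X$ and $X'$.
\end{theorem}

\begin{proof}
We use induction on $n+n'$. Compute the prime decompositions of $X$ and $X'$, and choose $\epsilon<1/20$ less than half the systole of every hyperbolic piece of every summand. Apply Theorem~\ref{thm:patterns} to each summand with boundary. Let $F$ and $F'$ be the unions of the resulting sets of slopes for $X$ and for $X'$. To each closed summand assign the constant pattern given by its standard decomposition.

Call $(s,s')$ \emph{short} if some $\Tw(X)$--translate of $s$ has an entry in $F$, or some $\Tw(X')$--translate of $s'$ has an entry in $F'$. For $r\in F$, let $X(r)$ be the result of filling only the torus containing $r$. Since $R(X,X')$ is invariant under twists, the short pairs in it are the union of the sets
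\[
\Tw(X)\cdot\bigl(\{r\}\times R(X(r),X')\bigr),\qquad r\in F,
\]
and the corresponding sets for $F'$. By induction these are computable finite unions of polynomial families. When $n+n'=0$ there are no short pairs.

It now suffices to compute finitely many polynomial families which lie in $R(X,X')$ and contain all its pairs that are not short. Let $(s,s')$ be such a pair. By Theorem~\ref{thm:patterns}, the filled summands of $X$ are the prime summands of $X(s)$, and each has its standard decomposition given by one of our patterns. The same holds for $X'(s')$. By the uniqueness of prime and standard decompositions, the summands of $X(s)$ are carried to those of $X'(s')$ by homeomorphisms which take blocks to blocks.

We express the existence of such homeomorphisms by equations. First make the following choices, for which there are finitely many possibilities:
\begin{itemize}
\item a pattern for each summand;
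\item a bijection from the blocks for $X$ to the blocks for $X'$, matching homeomorphic blocks, together with a compatible bijection of boundary tori which respects the pairings;
\item an isometry, inducing this bijection of tori, for each matched pair of hyperbolic blocks;
\item the signs for each matched pair of bundles or solid tori.
\end{itemize}
For the bundles and solid tori, introduce variables $p_i$ as in (\ref{eq:bundle}), with one linear equation for each bundle. The map on every boundary torus of these blocks and of the hyperbolic blocks is now a word. Suppose that a gluing matrix $M$ is matched with $M'$, and that $g_1$ and $g_2$ are the maps on its source and target. The homeomorphisms of blocks fit together along this torus, after an isotopy, exactly when
\begin{equation}\label{eq:match}
g_2M=M'g_1 .
\end{equation}

A block $T^2\times I$ occurs only as the single block of a torus bundle. If two of these are matched, with monodromies $U$ and $U'$, the condition is that $U$ be conjugate to $(U')^{d}$ by a matrix of determinant $d$, for $d=1$ or $d=-1$. For our pair $(s,s')$ the monodromies are Anosov. So, after one more finite choice, Lemma~\ref{lem:words}(2) replaces the condition by an equation $C_iU=(U')^dC_i$ between words.

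We have obtained finitely many systems of equations. Every pair in $R(X,X')$ which is not short comes from a solution of one of them. Conversely, every solution gives a homeomorphism $X(s)\cong X'(s')$, because patterns are valid for all values of their variables.

Each free matrix occurs in exactly one equation, as $M$ or $M'$ in (\ref{eq:match}). If an equation contains a free matrix, solve for it and discard the equation. If it contains two, solve for one and leave the other arbitrary. The matrices found in this way have determinant $-1$ and are polynomial in the remaining variables. What is left is a system to which Lemma~\ref{lem:words}(1) applies. The matrices left arbitrary range over a coset of $\SL$, which is a polynomial family. Since $s$ and $s'$ are polynomial in the variables, the solutions give a computable finite union of polynomial families.
\end{proof}

\begin{corollary}\label{cor:cosmetic}
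For knots and links in arbitrary closed manifolds, there are algorithms to decide
\begin{enumerate}
\item whether two different surgeries on a given knot yield the same manifold;
\item whether a given hyperbolic link has two surgeries which yield the same manifold but are not related by a homeomorphism of its exterior;
\item whether two given links have homeomorphic surgeries in which no slope is a meridian.
\end{enumerate}
\end{corollary}

\begin{proof}
Each question asks whether some $R(X,X')$ has a point outside a computable finite union of linear subspaces. In the second, this is because the exterior has finitely many isometries. A polynomial family has irreducible Zariski closure, so it lies in a finite union of subspaces only if it lies in one of them. That is a matter of checking polynomial identities.
\end{proof}

We turn to Questions 1 and 2. Let $L$ be a link in $Y$ with exterior $X$, and let $S=R(X,Y)$ be the set of $s$ with $X(s)\cong Y$. For $s\in S$, the cores of the filling form a link $L_s$ in $Y$. Every link in $Y$ with exterior $X$ arises in this way, so Theorem~\ref{thm:main} parametrizes all of them. The links $L_s$ and $L_{s'}$ are equivalent exactly when a homeomorphism of $X$ carries $s$ to $s'$, up to signs.

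To account for equivalences, we define the \textbf{type} $\tau(s)$ of a tuple. It is a list of integers, with the following contributions from the prime summands of $X$.
\begin{itemize}
\item A solid torus contributes the algebraic intersection number of its slope with its meridian.
\item A summand $T^2\times I$ contributes the algebraic intersection number of its two slopes.
\item A summand $K$, or a hyperbolic piece, contributes the coordinates of its slopes.
\item Any other Seifert piece which meets $\partial X$, with slopes $a_i\sigma+b_if$, contributes the $a_i$ and the integer $c=\sum_i b_i\prod_{j\neq i}a_j$.
\end{itemize}
The map $\tau$ is polynomial and is invariant under $\Tw(X)$.

\begin{theorem}\label{thm:links}
The links in $Y$ with exterior $X$ fall into finitely many equivalence classes if and only if $\tau$ is constant on each of the polynomial families making up $S$.
\end{theorem}

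\begin{proof}
A polynomial map is constant or takes infinitely many values. It therefore suffices to show that the tuples of one type form finitely many $\Tw(X)$--orbits, and that the images of one tuple under homeomorphisms of $X$ have finitely many types.

For the first claim, consider a Seifert piece with given $a_i$ and $c$. If no $a_i$ is zero, twist until $0\le b_i<|a_i|$ for all $i>1$. Then $c$ determines $b_1$. If $a_1=0$, say, then twists fix the first slope, and we can reduce every $b_i$ with $a_i\neq0$ in the same way. The remaining $b_i$ are $\pm1$. For a solid torus, twisting reduces the slope modulo its intersection number with the meridian, unless it is the meridian. For $T^2\times I$, move the first slope to a fixed vector and then argue as for the solid torus. This gives a computable finite set of representatives for each type.

For the second claim, recall that a homeomorphism of $X$ agrees on $\partial X$ with homeomorphisms between its prime summands, by the uniqueness of the prime decomposition \cite{Hem76}. We may assume that these permute the JSJ pieces. For solid tori and copies of $T^2\times I$ the contribution to the type changes at most by sign. For $K$ and for hyperbolic pieces there are finitely many boundary maps.

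For any other Seifert piece, the fibration is preserved, so the $a_i$ are permuted up to sign. If one of them is zero, this leaves finitely many values for $c$. Otherwise, fill each remaining boundary torus of the piece along a slope determined by the adjacent piece. Use a fiber if that piece is Seifert, and a slope that is shortest among those different from $f$ if it is hyperbolic. There are finitely many such choices, and homeomorphisms permute them and preserve the resulting Euler number. Hence $\sum b_i/a_i$, and with it $c$, takes finitely many values.
\end{proof}

\begin{algorithm}\label{alg}
An algorithm for counting the links in $Y$ with the same complement as $L$, and so for deciding whether $L$ is determined by its complement.
\end{algorithm}

Compute the families making up $S$, and compose each with $\tau$. If some composite is not constant, there are infinitely many links. Otherwise we have a finite list of types. For each, write down the representatives found in the last proof, and discard those $s$ for which $X(s)\not\cong Y$.

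It remains to decide, for two of the surviving tuples, whether a homeomorphism of $X$ carries one to the other up to signs. We try all matchings of the summands with boundary. For solid tori and copies of $T^2\times I$ the question is settled by the normalizations above, allowing for signs and for exchanging the two ends. Any other summand is divided, canonically up to homeomorphism, into the original blocks of Theorem~\ref{thm:patterns}, with $K$ counted as one block. We impose the equations (\ref{eq:bundle}) and (\ref{eq:match}) on these blocks, together with the conditions that slopes go to slopes. These last conditions are linear in the $p_i$, so Lemma~\ref{lem:words} decides whether there is a solution. The result is a list of the links without repetition, and $L$ is determined by its complement exactly when the list has one member.

We make no claim that this algorithm is efficient, and our last results indicate that no algorithm for the problem can be. They encode a formula by slopes, one for each literal, and by a commutator for each clause. An encoding of this kind was used by de Mesmay, Rieck, Sedgwick and Tancer \cite{dMRST20} to show that recognizing link exteriors is NP--hard. We need in addition to control every filling that gives $S^3$.

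\begin{theorem}\label{thm:boolean}
For every Boolean formula $\Phi$ there is a manifold $X$ such that the equivalence classes of links in $S^3$ with exterior $X$ are in bijection with the satisfying assignments of $\Phi$.
\end{theorem}

\begin{proof}
Write $\Phi$ as a conjunction of nonempty clauses in variables $x_1,\dots,x_r$, with no variable repeated in a clause. Add the \emph{extra} clauses $x_i\vee\neg x_i$. Number the literals $2,\dots,2r+1$. Place Whitehead links in disjoint balls $B_1,\dots,B_r$ in $S^3$, and label the two components in $B_i$ by the literals $x_i$ and $\neg x_i$. Let $X_0$ be the exterior of their union. We write slopes as fractions in the usual way. An assignment $\alpha$ determines a tuple $s_\alpha$, whose slope at literal $j$ is $1/j$ if the literal is true and $1/0$ if it is false. Then $X_0(s_\alpha)\cong S^3$. The core at a false literal is a twist knot with $j$ full twists, where $j$ is the number of the opposite literal. These twist knots are hyperbolic and pairwise distinct.

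Let $Q$ be a collar of $\partial X_0$. For each occurrence of literal $j$ in a clause, take a curve of slope $1/j$ on the corresponding component of the frontier of $Q$, with all these curves disjoint. Given two curves $u,v$ on the frontier, we may enlarge $Q$ by attaching a thin solid torus along an annular neighborhood of each, and then joining these solid tori by a 1--handle. The added part is $\Sigma\times[0,1]$, where $\Sigma$ is a punctured torus, and $u\subset\Sigma\times0$ and $v\subset\Sigma\times1$ project to curves meeting once. Put $[u,v]=\partial\Sigma\times\frac12$. If, after some fillings, $u$ or $v$ bounds a disk in the filled $Q$, then compressing $\Sigma$ shows that $[u,v]$ does too.

For a clause with curves $u_1,\dots,u_m$, form $\eta=[\dots[[u_1,u_2],u_3],\dots,u_m]$. If the clause is not an extra one, choose the handle leading to $u_t$ to cross the boundary of the ball containing $u_t$ just once, and choose the earlier handles for this clause to miss that ball. Push all the curves $\eta$ off $Q$, framing them by its frontier. Form $X$ by replacing a neighborhood of each $\eta$ with a trefoil exterior $E$. The longitude of $E$ is glued to the meridian of $\eta$, and the meridian of $E$ to the framing curve.

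If $\alpha$ satisfies $\Phi$, then every $\eta$ bounds a disk in the union of $Q$ and the solid tori at the true literals. An innermost circle argument makes these disks disjoint. So the $\eta$ form a zero framed trivial link, and $X(s_\alpha)\cong S^3$.

Conversely, suppose $X(s)\cong S^3$. Collapsing each $E$ to a solid torus gives a map of degree one onto $X_0(s)$, so $X_0(s)\cong S^3$. Every $\eta$ is unknotted in this sphere. Otherwise, the nonsplit sublink containing a knotted $\eta$ would have an exterior with incompressible boundary, and $X(s)$ would have a summand containing an incompressible torus.

By homology, the slope of $s$ at literal $j$ has the form $1/q_j$. By \cite[Theorem 2]{MS01}, at least one of the two $q_j$ on each Whitehead link is zero. Let $j$ and $j'$ be opposite literals. In $X_0(s)$, the two curves of their extra clause have linking number $0$ and framings $\pm(j-q_j)$ and $\pm(j'-q_{j'})$. The Seifert matrix of the surface $\Sigma$ for this clause thus has determinant $\pm(j-q_j)(j'-q_{j'})$. This must vanish, since $\eta$ is unknotted. It follows that $s=s_\alpha$ for some assignment $\alpha$.

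Suppose that $\alpha$ makes some clause false. Each of its curves $u_t$ has nonzero winding number around a twist knot, and so is knotted. We show by induction that each successive bracket $[u,u_t]$ is knotted. If it were not, its genus one Seifert surface $\Sigma$ would contain a nonseparating unknotted curve. Consider the union of the outside of the ball containing $u_t$, the last handle, and the thin solid torus along $u_t$. This is a solid torus containing $\Sigma$, with core isotopic to $u_t$, in which $u$ is null-homologous. A nonseparating curve on $\Sigma$ therefore either is isotopic to $u$ or has nonzero winding number in a knotted solid torus. In both cases it is knotted. So $\eta$ is knotted, a contradiction, and $\alpha$ satisfies $\Phi$.

Finally, we recover $\alpha$ from the link $L_{s_\alpha}$. The disks bounded by the $\eta$ miss the cores at the false literals, so these components are the twist knots described above. Now leave a true literal unfilled. The curve $\eta$ of its extra clause becomes knotted if we fill that torus along $1/0$, by the computation of the Seifert matrix. Hence the torus around $\eta$ is incompressible, and the group of the corresponding component contains $\pi_1(E)$. This subgroup is nonabelian with nontrivial center, so the component is not hyperbolic. The hyperbolic components of $L_{s_\alpha}$ therefore determine $\alpha$.
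\end{proof}

In particular, every positive integer is the exact number of links in $S^3$ with some complement.

\begin{corollary}\label{cor:hard}
For links given as subcomplexes of a triangulation of $S^3$, the property of being determined by the complement is decidable and coNP--hard.
\end{corollary}

\begin{proof}
Decidability is given by Algorithm~\ref{alg}. Let $\Psi$ be an instance of 3--SAT in variables $x_1,\dots,x_r$, and let $y$ be a new variable. Let $\Phi$ have a clause $\neg y\vee C$ for each clause $C$ of $\Psi$, and a clause $y\vee\neg x_i$ for each $i$. The assignment making every variable false satisfies $\Phi$, and it is the only one exactly when $\Psi$ is unsatisfiable. The clauses of $\Phi$ have at most four literals, so the brackets in the proof of Theorem~\ref{thm:boolean} have bounded depth, and the link belonging to this assignment can be built in polynomial time. It is determined by its complement if and only if $\Psi$ is unsatisfiable.
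\end{proof}

\end{document}
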